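# PATHWISE UNIQUENESS FOR ONE DIMENSIONAL EQUATIONS WITH MULTIPLICATIVE FRACTIONAL NOISE

Claude

*Autonomous unpublished manuscript*

> **Abstract.** We prove strong existence and pathwise uniqueness for a one dimensional equation driven by several fractional Brownian motions of index $H>1/3$, when the noise coefficient is nondegenerate and Hölder continuous of order greater than $(1-H)/(2H)$. This is half the order needed to define the equation by Young or rough integration. The drift may be a distribution.

Let $B$ be an $m$-dimensional fractional Brownian motion with Hurst index $H\in(1/3,1)$. Let $\sigma:\mathbb R\to\mathbb R^m$ be Hölder continuous and let $b$ be a distribution on $\mathbb R$. We study the real-valued equation
$$X_t=x_0+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\cdot dB_s,\qquad 0\le t\le 1.\tag{1}$$
Our filtrations $\{\mathcal F_t\}$ satisfy the usual conditions and are tied to $B$ by the Mandelbrot–Van Ness representation
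$$B_t=\widehat B_t+c_H\int_0^t(t-r)^{H-1/2}\,dW_r,\tag{2}$$
where $W$ is an $\{\mathcal F_t\}$-Brownian motion and $\widehat B$ is a continuous $\mathcal F_0$-measurable process. Let $\mathbb B_{st}=\int_s^t(B_u-B_s)\otimes dB_u$ be the canonical iterated integral, and set
$$\gamma_0=\frac{1-H}{2H},\qquad \beta=\frac{1+H}{2}.$$

We write $C^r$ for the Besov space $B^r_{\infty,\infty}(\mathbb R)$. For $0<r<1$ this is the space of bounded $r$-Hölder functions, and we use the Hölder norm. A function is *smooth* if it and all its derivatives are bounded. For a path $Z$ put $Z_{st}=Z_t-Z_s$. For any function of two times put $[Z]_r=\sup_{s<t}|Z_{st}|/(t-s)^r$.

Call a continuous process $X$ *controlled* if $R_{st}=X_{st}-\sigma(X_s)\cdot B_{st}$ satisfies $[R]_\beta<\infty$ a.s. Put $X'=\sigma(X)$. For a smooth pair $U=(f,g)$, with $f$ real-valued and $g$ taking values in $\mathbb R^m$, let
$$I^U_{st}(X)=\int_s^t f(X_u)\,du+\lim\sum_{[u,v]}\Big(g(X_u)\cdot B_{uv}+\big(X'_u\otimes g'(X_u)\big):\mathbb B_{uv}\Big).\tag{3}$$
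The limit, taken over partitions of $[s,t]$, is the usual rough integral. It exists when $\sigma$ has order greater than $\gamma_0$.

Let $P_w$ be convolution with the centered Gaussian density of variance $w$, and put $V=(b,\sigma)$ and $V_n=P_{1/n}V$. A *solution* of (1) is an adapted controlled process $X$ such that $I^{V_n}_{0t}(X)\to X_t-x_0$ in probability for each $t$. It is *strong* if it is adapted to the augmented filtration of $B$. *Pathwise uniqueness* means that two solutions with the same $B$ and $x_0$ are indistinguishable, each being allowed its own filtration.

**Theorem 1.** *Suppose $H\in(1/3,1)$, $\kappa<\gamma_0<\gamma$, $b\in C^{-\kappa}$, $\sigma\in C^\gamma$ and $\inf|\sigma|>0$. Then (1) has a strong solution and pathwise uniqueness holds. If $\widetilde X$ is the solution for another such pair $(\tilde b,\tilde\sigma)$, then*
$$\mathbf E\sup_{t\le1}|X_t-\widetilde X_t|\le C\big(\|b-\tilde b\|_{C^{-\kappa}}+\|\sigma-\tilde\sigma\|_{C^\gamma}\big)^\eta .$$
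*Here $\eta>0$ depends only on $H,\gamma,\kappa$. The constant $C$ depends in addition on $m$, on upper bounds for the norms of the coefficients, and on lower bounds for $|\sigma|$ and $|\tilde\sigma|$.*

When (1) makes sense as a Young equation, adaptedness can be dropped.

**Theorem 2.** *Suppose $H>1/2$, $\sigma\in C^\mu$ with $\mu>(1-H)/H$, $\inf|\sigma|>0$, and $b\in C^\nu$ with $\nu>0$. Fix $x_0$. For almost every path of $B$, the Young equation (1) has exactly one solution among functions that are Hölder continuous of every order less than $H$.*

For $b=0$, the deterministic theory gives existence when $\gamma>(1-H)/H$ and uniqueness when $\gamma>1/H$; see [D]. The best earlier result we know for general nondegenerate $\sigma$ is that of Matsuda and Mayorcas [MM], which improves on [MP]. They prove pathwise uniqueness in every dimension when
$$\gamma>\max\Big\{\frac1{2H},\frac{1-H}{H}\Big\}.$$
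They point out the gap between existence and uniqueness for $H>1/2$, and conjecture that uniqueness fails in general below $1/(2H)$. They also ask about path-by-path uniqueness, and about equations in which both $b$ and $\sigma$ are irregular.

In dimension one, Theorem 2 closes this gap and Theorem 1 goes below the classical existence threshold. For example, at $H=3/4$ the required order drops from $2/3$ to $1/6$. At $H=1/2$ we have $\gamma_0=1/2$, the exponent in the theorems of Yamada and Watanabe [YW] and of Bass and Chen [BC].

If $m=1$, a change of variable formally makes the noise additive. No such change is available for $m\ge2$ unless the components of $\sigma$ are proportional. For additive noise see [CG] and [BM], and for regular $\sigma$ with irregular drift see [DG]. In [BM], uniqueness in law is proved for $H\le 1/2$ and $\kappa<\gamma_0$, with pathwise uniqueness on the line in part of that range. Our definition of a solution follows [BC] and [BM].

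The main estimate below says that two solutions within distance $h$ of each other move apart by much less than $h$ in time $h$. A small additional drift therefore keeps one above the other, while changing its law very little.

We begin by fixing exponents. Since $H>1/3$, we have $0<\gamma_0<1$. Choose $\delta>0$ so small that
$$\gamma_0+10\delta/H<\min(\gamma,1),\qquad \gamma_0-10\delta/H>\max(\kappa,0).$$
From now on $\gamma$ and $\kappa$ denote the left sides of these two inequalities. Put $\alpha=H-\delta$ and $\theta=\beta-\alpha$. Then
$$H(1+\gamma)=1-H\kappa=\beta+10\delta,\qquad \beta+\theta=1+\delta,\qquad 10\delta<\frac{1-\alpha}2\le\theta\le\alpha\gamma<\alpha.\tag{4}$$
In particular $2\alpha>\beta$ and $\alpha+\beta>1$.

For $U=(f,g)$ let $\|U\|=\|f\|_{C^{-\kappa}}+\|g\|_{C^\gamma}$. Because we have weakened both exponents, $\|V_n-V\|\to0$. Fix $L\ge1$ and call $(b,\sigma)$ *admissible* if its norm is at most $L$ and $|\sigma|\ge1/L$.

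The letters $c,C$ denote positive constants depending only on $H,m,\delta,L$, and on $p$ when an $L^p$ norm is taken. The letter $K$ denotes a random variable with $K\ge1$ and $\|K\|_p\le C$ for every $p<\infty$. All may change from line to line. The variable $K$ may depend on the processes and functions being considered, but the bounds on its moments may not.

We use three facts from rough path theory; see [FV], Chapters 10, 12 and 15, and [FH], Chapters 4 and 8.

(a) We have $[B]_\alpha+[\mathbb B]_{2\alpha}\le K$. The dyadic piecewise linear interpolations of $B$, with their iterated integrals, converge to $(B,\mathbb B)$ as rough paths in $L^2$. They therefore converge a.s. along a deterministic subsequence, which we fix.

(b) For smooth $V$, equation (1) has a classical rough path solution. It is adapted to $B$, is controlled, and satisfies $X_t=x_0+I^V_{0t}(X)$. It depends continuously on the starting point and on the driving rough path.

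(c) Let $G$ be a vector-valued path and $G'$ a matrix-valued path, and put $Q_{ru}=G_{ru}-B_{ru}^{T}G'_r$. If $[Q]_\beta+[G']_\theta<\infty$, the sums $\sum(G_u\cdot B_{uv}+G'_u:\mathbb B_{uv})$ over partitions of $[s,t]$ converge. Their limit differs from $G_s\cdot B_{st}+G'_s:\mathbb B_{st}$ by at most
$$C([B]_\alpha+[\mathbb B]_{2\alpha})([Q]_\beta+[G']_\theta)(t-s)^{\alpha+\beta}.$$
This is the sewing lemma.

Consider any pair of paths $(Z,Z')$ with values in $\mathbb R\times\mathbb R^m$ and $|Z'|\le L$. Put $R_{st}=Z_{st}-Z'_s\cdot B_{st}$ and
$$N_J(Z)=[Z']_\theta+[R]_\beta,$$
with the seminorms taken over the interval $J$. We omit $J$ when it is $[0,1]$. If $N(Z)<\infty$, then (c) and Taylor's formula show that (3) defines $I^U(Z)$. They also show that the sum in (3) over a partition of mesh $q$ differs from its limit by at most
$$K(\|g'\|_\infty+\|g''\|_\infty)(1+N(Z))\,q^{\alpha+\beta-1}.\tag{5}$$

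For $|a|\le L$, the *frozen path* $u\mapsto x+a\cdot B_{vu}$, with derivative $a$, has $N=0$. Let $F^U_{st}(v,x,a)$ be the value of $I^U_{st}$ on this path. For $0<\ell\le1$ put
$$|U|_\ell=\ell\|f\|_\infty+\ell^{1+\alpha}\|f'\|_\infty+\sum_{k=1}^3\ell^{(k+1)\alpha}\|g^{(k)}\|_\infty .$$

**Lemma 1.** *There is a single $K$ such that, for all smooth $U$, all $Z,x,a$ as above, and all $v\le s\le t\le v+2\ell$,*
$$|I^U_{st}(Z)-F^U_{st}(v,x,a)|\le K|U|_\ell\Big(\ell^{-\alpha}|Z_v-x|+|Z'_v-a|+\ell^\theta N_{[v,t]}(Z)\Big).$$

**Proof.** Let $\Delta$ be the expression in parentheses and let $Y$ be the frozen path. Put $D=Z-Y$ and $D'=Z'-a$. For $v\le r\le u\le t$ write $\tau=(u-r)/\ell\le2$. Since $D_{ru}=D'_r\cdot B_{ru}+R_{ru}$, we have
$$|D'_{ru}|\le\Delta\tau^\theta,\quad |D'_r|\le C\Delta,\quad |R_{ru}|\le\Delta\ell^\alpha\tau^\beta,\quad |D_{ru}|\le K\Delta\ell^\alpha\tau^\alpha,\quad |D_r|\le K\Delta\ell^\alpha .$$
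The last bound shows that the two integrals of $f$ differ by at most $K|U|_\ell\Delta$.

Put $M=\ell^{-\alpha}|U|_\ell$, so that $\|g^{(k)}\|_\infty\le M\ell^{-k\alpha}$ for $k=1,2,3$. We apply (c) to
$$G=g(Z)-g(Y),\qquad G'=Z'\otimes\big(g'(Z)-g'(Y)\big)+D'\otimes g'(Y).$$
We have $|G|\le KM\Delta$ and $|G'|\le KM\Delta\ell^{-\alpha}$. Also,
$$\begin{aligned}|G'_{ru}|&\le3\|g'\|_\infty|D'_{ru}|+L\|g''\|_\infty|D_{ru}|+\big(L\|g'''\|_\infty|D_r|+\|g''\|_\infty|D'_r|\big)|Y_{ru}|\\&\le KM\Delta\ell^{-\alpha}\tau^\theta .\end{aligned}$$

Let $T(y,e)=g(y+e\cdot B_{ru})-g(y)-g'(y)\,e\cdot B_{ru}$. Then
$$Q_{ru}=g(Z_u)-g(Z_r+Z'_r\cdot B_{ru})+T(Z_r,Z'_r)-T(Y_r,a).$$
Bounding the derivatives of $T$ in $y$ and $e$ gives
$$|Q_{ru}|\le\|g'\|_\infty|R_{ru}|+C|B_{ru}|^2\big(\|g'''\|_\infty|D_r|+\|g''\|_\infty|D'_r|\big)\le KM\Delta\tau^\beta .$$
By (c), the two rough integrals differ by at most $KM\Delta\ell^\alpha=K|U|_\ell\Delta$. Each $K$ in this proof is a fixed polynomial in $[B]_\alpha$ and $[\mathbb B]_{2\alpha}$. $\square$

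Taking $Z$ to be another frozen path, we obtain
$$|F^U_{st}(v,x,a)-F^U_{st}(v,\bar x,\bar a)|\le K|U|_\ell\big(\ell^{-\alpha}|x-\bar x|+|a-\bar a|\big).\tag{6}$$
The choice $\bar x=x$, $\bar a=0$ gives
$$|F^U_{st}(v,x,a)-g(x)\cdot B_{st}|\le K|U|_\ell .\tag{7}$$

Now suppose only that $\|U\|\le1$. Let $U=\sum_{j\ge0}U_j$, with $U_j=(f_j,g_j)$, be its Littlewood–Paley decomposition. By [BCD], Lemmas 2.1 and 2.4, we have for each fixed $k$
$$\|f_j^{(k)}\|_\infty\le C2^{j(k+\kappa)},\qquad\|g_j^{(k)}\|_\infty\le C2^{j(k-\gamma)},\qquad\|P_w\phi\|_\infty\le Ce^{-cw4^j}\|\phi\|_\infty .\tag{8}$$
In the last inequality $j\ge1$, and $\phi$ is any component of $U_j$ or of a derivative of $U_j$.

To the $j$th block we attach the time scale
$$\ell_j=2^{-j/(H+\delta)}.$$
For $0<h\le1$ let $U^h=(f^h,g^h)$ be the sum of the blocks with $\ell_j\ge h$. When $\ell=\ell_j$,
$$\ell^{(k+1)\alpha}2^{j(k-\gamma)}=\ell^{H(1+\gamma)-\delta(2k+1-\gamma)},\qquad \ell^{1+k\alpha}2^{j(k+\kappa)}=\ell^{1-H\kappa-\delta(2k+\kappa)}.$$
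Using (4) and (8), and summing geometric series, we get
$$|U_j|_{\ell_j}+\ell_j^\alpha\|g_j\|_\infty\le C\ell_j^{\beta+3\delta},\qquad |U^h|_h+h^\alpha\|g-g^h\|_\infty\le Ch^{\beta+3\delta}.\tag{9}$$

Let $\ell=\ell_j$ and $v\le s\le t\le v+2\ell$. By (7), (9) and Lemma 1,
$$|F^{U_j}_{st}(v,x,a)|\le K\ell^{\beta+3\delta},\tag{10}$$
$$|I^{U_j}_{st}(Z)-F^{U_j}_{st}(v,Z_v,Z'_v)|\le KN_{[v,t]}(Z)\,\ell^{1+4\delta}.\tag{11}$$

Say that $(x,a)$ and $(\bar x,\bar a)$ are *$h$-close* if $|x-\bar x|\le h$ and $|a-\bar a|\le2Lh^\gamma$. For such pairs and $\ell\le h$,
$$|F^{U_j}_{st}(v,x,a)-F^{U_j}_{st}(v,\bar x,\bar a)|\le Kh^{1/2}\ell^{1/2+3\delta}.\tag{12}$$
Indeed, (6) and (10) bound the left side by $K\ell^{\beta+3\delta}\min(1,h\ell^{-\alpha}+h^\gamma)$. Since $h^\gamma\le h^{(1-\alpha)/2}\le(h\ell^{-\alpha})^{1/2}$, the minimum is at most $2(h\ell^{-\alpha})^{1/2}$. Finally, $\beta-\alpha/2\ge1/2$.

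Both (11) and (12) also hold for $U^h$ with $\ell=h$. In that case (12) follows from (6) and (9) alone, because $h^{1-\alpha}\le h^{(1-\alpha)/2}$.

**Lemma 2.** *Suppose $\|U\|\le1$, $j\ge1$, $\ell=\ell_j$ and $v+2\ell\le1$. If $x,a$ are $\mathcal F_v$-measurable and $1/L\le|a|\le L$, then for every $p\ge2$,*
$$\big\|\mathbf E\big[F^{U_j}_{v+\ell,v+2\ell}(v,x,a)\mid\mathcal F_v\big]\big\|_p\le C\ell^2 .$$

**Proof.** Let $Y$ be the frozen path and fix $u\in[v+\ell,v+2\ell]$. By (2), $B$ is a Gaussian process conditionally on $\mathcal F_v$. Moreover $Y_u=z+\zeta$, where $z$ is $\mathcal F_v$-measurable and $\zeta$ is conditionally centered Gaussian with variance $w\in[c\ell^{2H},C]$. Thus $w4^j\ge c\ell^{-2\delta}$.

Let $S$ be a polynomial of degree at most two in finitely many values of $B$. Then
$$\mathbf E[S\mid\mathcal F_v,\zeta]=\sum_{k=0}^2q_k\,\mathrm{He}_k(\zeta/\sqrt w),$$
where the $\mathrm{He}_k$ are the Hermite polynomials, the $q_k$ are $\mathcal F_v$-measurable, and $q_k^2\le\mathbf E[S^2\mid\mathcal F_v]$. Let $\phi$ be $f_j$, or a component of $g_j$ or $g_j'$. Gaussian integration by parts and (8) yield
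$$|\mathbf E[\phi(Y_u)S\mid\mathcal F_v]|=\Big|\sum_{k=0}^2q_kw^{k/2}P_w\phi^{(k)}(z)\Big|\le C2^{3j}e^{-c\ell^{-2\delta}}\,\mathbf E[S^2\mid\mathcal F_v]^{1/2}.$$
By the $L^2$ convergence in (a), this bound also holds when $S$ is an entry of $\mathbb B_{uu'}$.

Divide $[v+\ell,v+2\ell]$ into $n$ equal parts and replace the rough integral by the corresponding sum. Apply the last bound to each term of the sum, and with $S=1$ to the integral of $f_j$. Together with (5), this bounds the norm in the statement by
$$C2^{3j}\big(ne^{-c\ell^{-2\delta}}+n^{1-\alpha-\beta}\big).$$
Since $2^j=\ell^{-(H+\delta)}$, it suffices to take $n=\lceil\ell^{-M}\rceil$ with $M$ a large constant. $\square$

Call a process $(Z,Z')$ *regular* if it is adapted, $1/L\le|Z'|\le L$, and $N(Z)<\infty$ a.s.

**Lemma 3.** *Let $\|U\|<\infty$ and let $Z,\bar Z$ be regular.*

*(i) The series $I^U_{st}(Z):=\sum_jI^{U_j}_{st}(Z)$ converges uniformly a.s., and for all $s<t$,*
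$$|I^U_{st}(Z)-g(Z_s)\cdot B_{st}|\le K\|U\|\big((t-s)^\beta+N_{[s,t]}(Z)(t-s)\big).$$

*(ii) For each $h\in(0,1]$ there is a $K$ with the following property. If $t-s\le h$, and $(Z_u,Z'_u)$ and $(\bar Z_u,\bar Z'_u)$ are $h$-close for all $u\in[s,t]$, then*
$$|I^U_{st}(Z)-I^U_{st}(\bar Z)|\le K\|U\|\big(1+N(Z)+N(\bar Z)\big)h^{1+2\delta}.$$

The series is linear in $U$, and by (5) it agrees with (3) when $U$ is smooth.

**Proof.** We may assume $\|U\|=1$. We first record a martingale estimate. For each $j\ge1$, with $\ell=\ell_j$, suppose we have variables $\xi_k$, $1\le k\le\ell^{-1}-1$, and a number $\lambda_j\ge\ell^{3/2}$. Suppose that $\xi_k$ is $\mathcal F_{(k+1)\ell}$-measurable and that, for every $p\ge2$,
$$\|\xi_k\|_p\le C\lambda_j,\qquad\|\mathbf E[\xi_k\mid\mathcal F_{(k-1)\ell}]\|_p\le C\ell^2 .$$
Subtract the conditional means and apply Burkholder's inequality to the even and odd indices separately. A sum of $n$ consecutive terms then has $L^p$ norm at most $C(\sqrt n\,\lambda_j+n\ell^2)\le C\sqrt n\,\lambda_j$.

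There are at most $\ell^{-2}$ such sums, and $\sum_j\ell_j^{p\delta-2}<\infty$ for $p>2/\delta$. Adding up $p$th moments, we find one $K$ such that, for all $j$ and all sums of $n$ consecutive terms,
$$\Big|\sum\xi_k\Big|\le K\ell_j^{-\delta}\sqrt n\,\lambda_j .\tag{13}$$

Now let $t-s\le h$ and $\ell=\ell_j<h$. Call $[k\ell,(k+1)\ell]$ an *inner* interval if $s\le(k-1)\ell$ and $(k+1)\ell\le t$. The inner intervals are consecutive and there are at most $h/\ell$ of them. The rest of $[s,t]$ can be cut into at most three intervals of length at most $\ell$.

On each inner interval replace $Z$ by the path frozen at time $(k-1)\ell$. On each remaining interval replace it by the path frozen at the left endpoint. By (11), this changes $I^{U_j}_{st}(Z)$ by at most
$$KN_{[s,t]}(Z)\,h\,\ell^{4\delta}.\tag{14}$$

For (i), take
$$\xi_k=F^{U_j}_{k\ell,(k+1)\ell}(v,Z_v,Z'_v),\qquad v=(k-1)\ell .$$
By (10) and Lemma 2, estimate (13) holds with $\lambda_j=\ell^{\beta+3\delta}$. Use (10) on the remaining intervals. Since $\beta\ge1/2$, we obtain
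$$|I^{U_j}_{st}(Z)|\le K\big(h^\beta+N_{[s,t]}(Z)h\big)\ell^{2\delta},$$
with $K$ independent of $j,s,t,h$. The choice $h=1$ gives uniform convergence.

Next choose $h=t-s$ and sum over $\ell_j<h$. For the other blocks, (7), (9) and (11) give
$$|I^{U^h}_{st}(Z)-g(Z_s)\cdot B_{st}|\le K\big(h^\beta+N_{[s,t]}(Z)h\big).$$
This proves (i).

For (ii), fix $h$ and first consider the blocks with $\ell=\ell_j<h$. Let $A_k$ be the event that the two processes are $h$-close at time $v=(k-1)\ell$, and take
$$\xi_k=\mathbf 1_{A_k}\Big(F^{U_j}_{k\ell,(k+1)\ell}(v,Z_v,Z'_v)-F^{U_j}_{k\ell,(k+1)\ell}(v,\bar Z_v,\bar Z'_v)\Big).$$
Since $A_k\in\mathcal F_v$, Lemma 2 and (12) show that (13) holds with $\lambda_j=h^{1/2}\ell^{1/2+3\delta}$.

If $[s,t]$ is as in (ii), the indicator equals one for every inner interval. These intervals therefore contribute at most
$$K\ell^{-\delta}(h/\ell)^{1/2}h^{1/2}\ell^{1/2+3\delta}=Kh\ell^{2\delta}.$$
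By (12), the same bound holds for the remaining intervals. Adding the errors (14), we get
$$|I^{U_j}_{st}(Z)-I^{U_j}_{st}(\bar Z)|\le K\big(1+N(Z)+N(\bar Z)\big)h\ell^{2\delta}.$$
Sum over $\ell_j<h$, and treat $U^h$ by (11) and (12) with $v=s$ and $\ell=h$. $\square$

**Lemma 4.** *Let $V=(b,\sigma)$ be admissible and let $X$ be adapted and controlled. Then $(X,\sigma(X))$ is regular. If moreover*
$$X_t=x_0+I^V_{0t}(X)+\int_0^t\rho_u\,du$$
*with $|\rho|\le L^2$, then $N(X)+[X]_\alpha\le K$.*

**Proof.** On any interval $J$ we have $[X]_\alpha\le K+[R]_\beta$. Since $\theta\le\alpha\gamma$, we also have $[\sigma(X)]_\theta\le L(1+[X]_\alpha)$. Thus $N_J(X)\le K+C[R]_{\beta,J}<\infty$, which is the first assertion.

The equation and Lemma 3(i) give a variable $K_1$, of the same type as $K$, such that for all $J$,
$$[R]_{\beta,J}\le K_1+K_1|J|^{1-\beta}[R]_{\beta,J}.$$
Put $r=(2K_1)^{-1/(1-\beta)}$. If $|J|\le r$, then $[R]_{\beta,J}\le2K_1$, and hence $[X]_{\alpha,J}\le K$. Covering $[0,1]$ by at most $1+1/r\le K$ such intervals, we get $[X]_\alpha\le K$. Finally, if $t-s>r$, then $|R_{st}|\le K\le Kr^{-\beta}(t-s)^\beta$. So $[R]_\beta\le K$. $\square$

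**Lemma 5.** *Let $V$ and $\widetilde V=(\tilde b,\tilde\sigma)$ be admissible, with $\widetilde V$ smooth and $\|V-\widetilde V\|\le h$, where $0<h\le1$. Let $X$ be adapted and controlled, with $X_t=x_0+I^V_{0t}(X)$. Let $\widetilde X$ be the classical solution for $\widetilde V$. Then*
$$\mathbf E\sup_{t\le1}|X_t-\widetilde X_t|\le Ch^{\alpha\delta/8}.$$

**Proof.** Put $\varepsilon=h^\delta$, and let $n$ be the power of two with $h^{-\delta/2}\le n<2h^{-\delta/2}$. Define $Y^+$ and $Y^-$, starting from $x_0$, by solving successively on the intervals $[i/n,(i+1)/n)$ the classical equations
$$dY^\pm_t=\tilde b(Y^\pm_t)\,dt+\tilde\sigma(Y^\pm_t)\cdot(dB_t\pm\varepsilon e^\pm_t\,dt),\qquad e^\pm_t=\tilde\sigma(Y^\pm_{i/n}).$$
Lemma 4 applies to each of $X,\widetilde X,Y^+,Y^-$.

We first show that $Y^+$ and $Y^-$ have nearly the same law. Write $e^+_t=\sum_{i<n}d_i\mathbf 1_{\{t\ge i/n\}}$, where $d_i$ is $\mathcal F_{i/n}$-measurable and $|d_i|\le2L$. Let
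$$\varphi_t=c'\sum_{i<nt}d_i\,(t-i/n)^{1/2-H}.$$
By the beta integral, $c'$ can be chosen so that
$$c_H\int_0^t(t-r)^{H-1/2}\varphi_r\,dr=\int_0^te^+_r\,dr .$$
The process $\varphi$ is adapted, and $\int_0^1|\varphi_t|^2dt\le Cn^2$ because $H<1$.

By Girsanov's theorem there is a measure $\mathbf Q$, equal to $\mathbf P$ on $\mathcal F_0$, under which $W+\varepsilon\int_0^\cdot\varphi_r\,dr$ is an $\{\mathcal F_t\}$-Brownian motion. By (2), $B^+=B+\varepsilon\int_0^\cdot e^+_r\,dr$ is a fractional Brownian motion under $\mathbf Q$. Pinsker's inequality bounds the total variation distance between $\mathbf P$ and $\mathbf Q$ by $C\varepsilon n\le Ch^{\delta/2}$.

For a continuous path $w$, solve the ordinary differential equations with coefficients $\widetilde V$ driven by the dyadic interpolations of $w$. Let $\Phi(w)$ be their limit along the subsequence in (a), when it exists. The path $B^+-B$ coincides with all its sufficiently fine dyadic interpolations. Hence (a) and (b) give $\widetilde X=\Phi(B)$ and $Y^+=\Phi(B^+)$ a.s.

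The laws of $Y^+$ and $\widetilde X$ are therefore within $Ch^{\delta/2}$ in total variation, and the same is true of $Y^-$. By Lemma 4 and the Cauchy–Schwarz inequality,
$$|\mathbf E(Y^+_t-Y^-_t)|\le Ch^{\delta/4}.\tag{15}$$

Next we compare paths. Let $D=Y^+-X$, so that
$$D_{st}=\varepsilon\int_s^t\tilde\sigma(Y^+_u)\cdot e^+_u\,du+I^{\widetilde V-V}_{st}(Y^+)+\big(I^V_{st}(Y^+)-I^V_{st}(X)\big).$$
Suppose that $t-s\le h$ and $|D|\le h$ on $[s,t]$. Since $[Y^+]_\alpha\le K$, the integrand in the first term is at least $L^{-2}-Kn^{-\alpha\gamma}$. By Lemma 3(i), the second term is at most $Kh^{1+\alpha}$ in absolute value. On $[s,t]$ we have $|\tilde\sigma(Y^+)-\sigma(X)|\le h+Lh^\gamma\le2Lh^\gamma$, so Lemma 3(ii) applies to the third term. Thus, for all such $s$ and $t$,
$$D_{st}\ge h^\delta\big(L^{-2}-Kn^{-\alpha\gamma}\big)(t-s)-Kh^{1+2\delta}.\tag{16}$$

Consider the event $\{K(n^{-\alpha\gamma}+h^\delta)<L^{-2}\}$, with the $K$ of (16). Its complement has probability at most $Ch^2$, since all moments of $K$ are bounded. On this event the right side of (16) is positive when $t-s=h$, and exceeds $-h$ whenever $t-s\le h$.

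We claim that on this event $D>-h$ throughout $[0,1]$. Otherwise, let $t_1$ be the first time $D=-h$, and let $t_0$ be the last zero of $D$ before $t_1$. Then $|D|\le h$ on $[t_0,t_1]$. Cut this interval into pieces of length $h$ and one final piece of length at most $h$. Adding the increments gives $D_{t_1}>-h$, a contradiction. Since (16) holds for all $s,t$ simultaneously, it does not matter that $t_0$ is not a stopping time.

The same argument applies to $X-Y^-$, and with $\widetilde X$ in place of $X$. So there is an event $\Omega_h$, with $\mathbf P(\Omega_h^c)\le Ch^2$, on which both $X$ and $\widetilde X$ stay between $Y^--h$ and $Y^++h$. By (15), Lemma 4 and the Cauchy–Schwarz inequality,
$$\mathbf E\big[(Y^+_t-Y^-_t+2h)\mathbf 1_{\Omega_h}\big]\le Ch^{\delta/4}.\tag{17}$$
It follows that $\mathbf E|X_t-\widetilde X_t|\le Ch^{\delta/4}$ for each $t$.

Finally, use this at the times $i/q$, $1\le i\le q$, together with $[X-\widetilde X]_\alpha\le K$. We get
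$$\mathbf E\sup_t|X_t-\widetilde X_t|\le C(qh^{\delta/4}+q^{-\alpha}).$$
Take $q=\lceil h^{-\delta/8}\rceil$. $\square$

**Proof of Theorem 1.** Choose $L$ so that $V$ is admissible and so is $V_n$ for all large $n$. Let $X^n$ be the classical solution for $V_n$. By Lemma 5, the sequence $X^n$ is Cauchy in $L^1(\Omega;C[0,1])$. Its limit $X$ is adapted to the augmented filtration of $B$. Passing to an a.s. convergent subsequence, we see from Lemma 4 and Fatou's lemma that $X$ is controlled.

Let $U$ be smooth. For a fixed partition, the sums in (3) for $X^n$ converge in probability to the sum for $X$. By (5) and Lemma 4, these sums approximate the integrals in $L^1$ uniformly in $n$. Hence $I^U_{0t}(X^n)\to I^U_{0t}(X)$ in probability. Also, by Lemmas 3(i) and 4,
$$\mathbf E|X^n_t-x_0-I^U_{0t}(X^n)|=\mathbf E|I^{V_n-U}_{0t}(X^n)|\le C\|V_n-U\| .$$
Fatou's lemma gives $\mathbf E|X_t-x_0-I^U_{0t}(X)|\le C\|V-U\|$. Taking $U=V_k$ and letting $k\to\infty$, we conclude that $X$ is a strong solution.

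Let $\bar X$ be any solution, with any filtration. Lemma 3(i), applied to $V-V_n$, shows that $\bar X_t=x_0+I^V_{0t}(\bar X)$. By Lemma 5, $X^n\to\bar X$. The processes $X^n$ are functions of $B$ alone, so $\bar X=X$.

For the stability estimate, choose $L$ to serve both pairs of coefficients. If $\|V-\widetilde V\|<1$, apply Lemma 5 to $V$ and $P_{1/n}\widetilde V$ and let $n\to\infty$. Otherwise use Lemma 4. The norm $\|\cdot\|$ is bounded by a constant times the norm in the statement, so the estimate holds with $\eta=\alpha\delta/8$. $\square$

**Proof of Theorem 2.** We may assume $\mu,\nu<1$. Decrease $\delta$ so that $\alpha(1+\mu)\ge1+2\delta$ and $\alpha\nu\ge2\delta$. Constants may now depend on $\mu,\nu$ and the corresponding norms of $\sigma,b$.

Since $2\alpha>1$, the terms containing $\mathbb B$ in (3) vanish in the limit. Also $P_{1/n}b\to b$ uniformly, and $P_{1/n}\sigma\to\sigma$ in $C^{\mu'}$ for every $\mu'<\mu$. By continuity of the Young integral, the solution from Theorem 1 solves the Young equation a.s.

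Let $y$ be any solution of the Young equation for a given path of $B$. Young's inequality gives $[y]_\alpha\le K(1+[y]_\alpha^\mu)$, so $[y]_\alpha\le K$. A second application gives
$$|y_{st}-b(y_s)(t-s)-\sigma(y_s)\cdot B_{st}|\le K(t-s)^{1+2\delta}.\tag{18}$$
Here $K$ depends on the path only through $[B]_\alpha$, so it is the same for all solutions $y$.

Given $h$, take $\widetilde V=V_k$ with $k$ so large that $\widetilde V$ is admissible and within $h$ of $V$, both in $\|\cdot\|$ and uniformly. Define $Y^\pm$ as in Lemma 5. The Hölder norms of $\widetilde V$ do not exceed those of $V$. So (18) holds for $Y^\pm$ with coefficients $\widetilde V$, once the term $\pm\varepsilon\int_s^t\tilde\sigma(Y^\pm_u)\cdot e^\pm_u\,du$ is also subtracted.

If $t-s\le h$ and $|Y^\pm_s-y_s|\le h$, then
$$|\tilde b(Y^\pm_s)-b(y_s)|(t-s)+|\tilde\sigma(Y^\pm_s)-\sigma(y_s)|\,|B_{st}|\le K(h^{1+\nu}+h^{\mu+\alpha})\le Kh^{1+2\delta}.$$
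Consequently (16) holds for $D=Y^+-y$ and for $D=y-Y^-$, with one $K$ for all solutions $y$. As before, there is an event $\Omega_h$, with $\mathbf P(\Omega_h^c)\le Ch^2$, on which every solution stays between $Y^--h$ and $Y^++h$. Estimate (17) holds for this event, and its integrand is nonnegative because a solution exists.

Let $h$ run through the sequence $2^{-i}$. By the Borel–Cantelli lemma and (17), almost surely $\Omega_h$ occurs for all large $i$, and $Y^+_t-Y^-_t+2h\to0$ for every rational $t$. Any two solutions then agree at rational times, and hence everywhere. $\square$

The exponent $\gamma_0$ for $\sigma$ in Theorem 1 cannot be lowered as long as all drifts with $\kappa<\gamma_0$ are allowed. To see this, take any exponents $0<\gamma<r<\kappa<\gamma_0$, with $m=1$ and $x_0=0$. Put
$$f_n(z)=n^r\cos nz,\qquad\Psi_n(z)=z+n^{-1-r}\sin nz,\qquad n\ge2,$$
and let $dZ^n=f_n(Z^n)\,dt+dB$. Since $f_n\to0$ in $C^{-\kappa}$, Theorem 1 gives $Z^n\to B$. Hence $X^n=\Psi_n(Z^n)\to B$.

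The process $X^n$ solves (1) with $\sigma_n=\Psi_n'\circ\Psi_n^{-1}$ and $b_n=(\Psi'_nf_n)\circ\Psi_n^{-1}$. We have $\|\sigma_n-1\|_{C^\gamma}=O(n^{\gamma-r})$. The function $b_n$ has period $2\pi/n$ and size $O(n^r)$. Its mean equals the mean of $(\Psi_n')^2f_n$, which is $1$, so $\|b_n-1\|_{C^{-\kappa}}=O(n^{r-\kappa})$. But the solution for $b=\sigma=1$ is $t+B_t$, and so continuous dependence on the coefficients fails. This example concerns stability only. We have not proved that $\gamma_0$ is optimal for pathwise uniqueness when $b=0$.

Several ingredients of the proof have been used before. Freezing a process one step before the interval of integration comes from the shifted forms [G], [MP] of Lê's stochastic sewing lemma [L], and is applied to multiplicative noise in [MM]. Adding a drift and paying for it with Girsanov's theorem is the basis of the generalized couplings in [KS] and [BM]. The end of Lemma 5 is a quantitative form of the principle that ordered solutions with the same law coincide, which is used for pathwise uniqueness in, for example, [BBKM] and [BB].
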